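\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\on}{\operatorname}
\newcommand{\ca}{\mathcal}
\newcommand{\G}{\ca{G}}
\newcommand{\K}{\ca{K}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\id}{\on{id}}
\newcommand{\VE}{\on{VE}}
\newcommand{\GV}{\on{GV}}
\newcommand{\SL}{\on{SL}}
\newcommand{\BG}{B\overline{\Gamma}_1}
\newcommand{\st}{\mathsf{t}}
\newcommand{\sr}{\mathsf{r}}
\newcommand{\sh}{\mathsf{h}}
\newcommand{\wh}{\widehat}
\newcommand{\wt}{\widetilde}
\renewcommand{\subset}{\subseteq}

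\begin{document}
\title[Van Est integration and the Godbillon--Vey class]{Van Est integration and the rationality problem for the Godbillon--Vey class}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The Godbillon--Vey class arises from the Gelfand--Fuks cocycle by van Est integration. Gelfand, Feigin and Fuks found that the ratio of its two periods on $S^3\times S^3$ is invariant under deformations of the foliation, and asked whether this ratio is always rational. We show that it takes every real value. More generally, on a closed connected manifold of dimension at most $8$ with vanishing Euler characteristic, \emph{every} real cohomology class of degree three is the Godbillon--Vey class of a smooth foliation. It follows that the first of Morita's discontinuous invariants is surjective. The proof constructs a right inverse to the period map on $H_2(\on{Diff}_c(\R))$ whose values commute in the Pontryagin ring.
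\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}
Van Est's theory produces group cocycles from Lie algebra cocycles. For Lie groups and Lie groupoids, Meinrenken and Salazar \cite{ms} gave a systematic construction of these integration maps, as right inverses to differentiation. Van Est theorems are also known for pseudogroups \cite{hae,ac} and for diffeomorphism groups \cite{nar}. The integrated cocycles serve as characteristic classes of flat bundles and foliations, by evaluation on cycles of the underlying \emph{discrete} group or \'etale groupoid. The van Est theorems do not say which values, or \emph{periods}, occur. For a semisimple Lie group, the classes are invariant under deformations of flat bundles, and consequently have only countably many periods (see \cite{cs}). This article concerns the oldest test of that principle in infinite dimensions.

The Gelfand--Fuks cocycle integrates to the Godbillon--Vey class $\GV(\ca{F})\in H^3(M;\R)$ of a codimension one foliation $\ca{F}$. Thurston \cite{th1} showed that a single period of this class can be any real number. Different periods, however, are not free to move independently. In 1974, Gelfand, Feigin and Fuks \cite{gff} observed that any smooth family of foliations satisfies
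\begin{equation}\label{eq:gff}
\GV(\ca{F}_s)\cup \tfrac{d}{ds}\GV(\ca{F}_s)=0.
\end{equation}
On $S^3\times S^3$, where $\GV$ is a pair of numbers $(a,b)$, the ratio $a:b$ is therefore constant as long as $(a,b)\neq 0$. They raised the question whether this ratio must be rational. Morita \cite{mor} placed the question in a general setting. If $\BG$ is Haefliger's classifying space for cooriented $C^\infty$ foliations of codimension one, then $\GV$ is a map $\BG\to K(\R,3)$, and it induces the \emph{discontinuous invariants}
\begin{equation}\label{eq:morita}
\GV_n\colon H_{3n}(\BG;\Z)\to H_{3n}(K(\R,3);\Z)=\wedge^n_\Q\R,\qquad n\ge 2.
\end{equation}
A foliation of $S^3\times S^3$ has $\GV_2=a\wedge b$. Morita asked whether these maps are non-trivial, and related the case $n=2$ to the commutativity of the Pontryagin product for $\on{Diff}_c(\R)$. Tsuboi \cite{ts1} proved that for transversely piecewise linear foliations, the corresponding ratio is indeed rational. To our knowledge, the smooth case has remained open. We will show that its answer is the opposite one.\medskip

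{\bf Cycles on the circle.} We begin with Thurston's cycles, which are built from two copies of $\SL_2(\R)$ acting on the circle. We modify them so that they depend \emph{additively} on their period, and so that additivity is witnessed by chains of bounded complexity, close to the identity. The periods are computed by the localized van Est theorem.\medskip

{\bf Cycles on the line.} We then transfer these cycles, with the same control, to the group $G=\on{Diff}_c(\R)$ of compactly supported $C^\infty$ diffeomorphisms. Let $c\colon H_2(G)\to\R$ be the period map of the integrated Gelfand--Fuks cocycle. We obtain a homomorphism
\[ \sigma\colon \R\to H_2(G),\qquad c\circ\sigma=\id.\]

{\bf Godbillon--Vey classes of foliations.} The main step is to prove that
\[ \sigma(a)*\sigma(b)=\sigma(b)*\sigma(a)\]
in $H_4(G)$, for \emph{all} real $a,b$. We deduce that the corresponding Whitehead products in $\pi_5(\BG)$ vanish, and arrive at the following result.

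\begin{theorem}\label{th:main}
Let $M$ be a closed manifold, and $u\in H^3(M;\R)$. Suppose that $\dim M\le 8$, or that the periods of $u$ span a $\Q$-vector space of dimension at most $2$. Then every cooriented hyperplane field on $M$ is homotopic to a $C^\infty$ foliation $\ca{F}$ with $\GV(\ca{F})=u$.
\end{theorem}

In particular, every pair $(a,b)$ occurs on $S^3\times S^3$, and $\GV_2$ is surjective. We do not decide the cases $n\ge 3$ of \eqref{eq:morita}.\medskip

The three topics above are treated in Sections \ref{sec:circle}, \ref{sec:line} and \ref{sec:gv}. Section \ref{sec:sum} provides the tool on which the argument rests: a primitive homology class of $G$ vanishes if it has smaller and smaller representatives, joined by smaller and smaller homologies. The use of infinite juxtapositions to kill homology classes goes back to Mather \cite{ma1}. It was applied to smooth foliations by Sergeraert \cite{ser}, and to the Godbillon--Vey invariant, in regularity below $C^2$, by Tsuboi \cite{ts2}. What is added here is a way of keeping \emph{all} the relations involved $C^\infty$-small, including those that move and rescale the cycles.

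\section{The Summation Lemma}\label{sec:sum}
Homology of groups will always mean integral homology of the underlying discrete group. A homomorphism and the induced map in homology are often denoted by the same letter.

\subsection{Primitive classes}
Let $H$ be a group, with diagonal $\Delta\colon H\to H\times H$. A class $\xi\in H_k(H)$, $k>0$, is \emph{primitive} if $\Delta_*\xi=\xi\times 1+1\times \xi$. Primitive classes form a subgroup, and are preserved by homomorphisms. By the K\"unneth formula, all classes in $H_1(H)$ are primitive, and so are all classes in $H_2(H)$ if $H$ is perfect. If $\phi,\psi\colon H\to H'$ are homomorphisms with commuting images, then their pointwise product satisfies
\begin{equation}\label{eq:add}
(\phi\cdot\psi)_*\xi=\phi_*\xi+\psi_*\xi
\end{equation}
for primitive $\xi$. Since homology commutes with direct limits, a primitive class always comes from a primitive class of a finitely generated subgroup.

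An automorphism of $H$ is \emph{locally inner} if it agrees with some inner automorphism on each finitely generated subgroup. Such automorphisms act trivially in homology.

\subsection{Groups of small sequences}
By a \emph{sequence} in $H$ we will mean an element of $H^\infty=\prod_{j\in\N} H/\bigoplus_{j\in\N}H$. Accordingly, statements about the terms of a sequence are understood to hold for all sufficiently large $j$. A homology class $\xi$ of a subgroup of $H^\infty$ determines a sequence of classes $\xi_j\in H_\bullet(H)$. The group $H^\infty$ has the endomorphisms
\[ (\st g)_j=g_{j+1},\qquad (\pi_Jg)_j=\begin{cases}g_j& j\in J,\\ 1& j\notin J,\end{cases}\qquad J\subset\N.\]
All groups of sequences used below, apart from auxiliary finitely generated subgroups, are preserved by these. By \eqref{eq:add}, their primitive classes satisfy
\begin{equation}\label{eq:partition}
\xi=\sum_J\pi_J\xi
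\end{equation}
when $J$ runs through a finite partition of $\N$.

For a diffeomorphism $g$ of $\R$, let $\|g\|_r$ be the $C^r$ norm of $g-\id$. If $r\ge1$ and $\|f\|_r,\|g\|_r\le \frac12$, then $\|fg\|_r$ and $\|f^{-1}\|_r$ are at most $C_r(\|f\|_r+\|g\|_r)$. Conjugation by $x\mapsto x/R$, for $R\ge 1$, multiplies $\|g\|_r$ by at most $R^r$.

We introduce a family of length scales
\[ \rho_\alpha(j)=\exp\int_\alpha^1 j^v\,dv,\qquad 0\le\alpha<1.\]
They satisfy $1\le \rho_\alpha(j+1)/\rho_\alpha(j)\le e$ and $\log\rho_\alpha(j)=o(j)$. For $\gamma<\alpha$ we have
\begin{equation}\label{eq:scales}
\tfrac{\alpha-\gamma}{2}\, j^{(\alpha+\gamma)/2}\le \log(\rho_\gamma/\rho_\alpha)\le j^\alpha.
\end{equation}
For $0<\alpha<1$, let $\G_\alpha\subset G^\infty$ be the group of sequences $g$ such that the rescaled maps $\bar g_j(x)=g_j(\rho_\alpha(j)x)/\rho_\alpha(j)$ are supported in a bounded interval independent of $j$, and satisfy
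\[ \|\bar g_j\|_r=O(e^{-Nj^\alpha})\quad\text{ for all } r,N.\]
The upper bound in \eqref{eq:scales} shows that $\G_\alpha\subset\G_\gamma$ for $\gamma<\alpha$. The lower bound shows that every positive power of $\rho_\alpha/\rho_\gamma$ is $O(e^{-Nj^\gamma})$ for all $N$. Put
\[ \G_{>\beta}=\bigcup_{\alpha>\beta}\G_\alpha,\qquad 0\le\beta<1.\]
In these groups, there is always room to move a given element by a conjugation that is itself small.

\begin{lemma}\label{lem:translate}
\begin{enumerate}
\item[(a)] If $b_j=O(\rho_\alpha(j))$ for some $\alpha>\beta$, then conjugation by the translations $x\mapsto x+b_j$ is a locally inner automorphism of $\G_{>\beta}$.
\item[(b)] The commutator subgroup $\G_{>\beta}'$ is perfect. Every locally inner automorphism of $\G_{>\beta}$ restricts to a locally inner automorphism of $\G_{>\beta}'$.
\end{enumerate}
\end{lemma}
\begin{proof}
(a) Let $H$ be a finitely generated subgroup. Decreasing $\alpha$, we may assume $H\subset\G_\alpha$. Choose $\gamma$ with $\beta<\gamma<\alpha$, and a bump function $\chi$ equal to $1$ near $0$. The sequence $x\mapsto x+b\,\chi(x/\rho_\gamma)$ lies in $\G_\gamma$, and agrees with the translations on the supports of the elements of $H$.

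(b) By (a), for any finitely generated $H$ there is $\tau\in\G_{>\beta}$ such that $\tau H\tau^{-1}$ commutes with $H$. For $g\in H$, the commutator $g^\flat=g\,\tau g^{-1}\tau^{-1}$ induces the same conjugation on $H$ as $g$ does. This proves the second claim. It also gives $[g,h]=[g^\flat,h]$ for $h\in H$. Repeating the argument for the group generated by $g^\flat$ and $h$, we get $[g,h]=[g^\flat,h^\flat]$.
\end{proof}

A dilation by a fixed factor is not small at any scale. It can, however, be divided into many small steps, which are then carried out simultaneously on disjoint copies of a cycle.

\begin{lemma}\label{lem:dilate}
Let $\lambda_j$ be a sequence in a compact subset of $(0,\infty)$. Conjugation by $x\mapsto\lambda_jx$ fixes all primitive classes in $H_k(\G_{>\beta})$.
\end{lemma}
\begin{proof}
Writing $\lambda$ as a quotient, we may assume $2\le\lambda_j\le\Lambda$. Let the given class $\xi$ come from a primitive class of a finitely generated subgroup $H\subset\G_\alpha$, where $\alpha>\beta$. The elements of $H$ are supported in $I=[-C\rho_\alpha,C\rho_\alpha]$ for some $C$. Choose $\gamma$ with $\beta<\gamma<\alpha$, and put
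\[ R=\rho_\gamma/\rho_\alpha,\qquad L=\lceil\sqrt R\rceil,\qquad A(x)=\lambda^{1/L}(x+\rho_\gamma)-\rho_\gamma,\]
omitting the index $j$. The affine map $A$ moves each point of $I$ to the right by at least $\rho_\gamma\log 2/(2L)$, which exceeds the length of $I$. Hence the intervals $A^i(I)$, $0\le i\le L$, are pairwise disjoint. They lie in $[-\rho_\gamma,2\Lambda\rho_\gamma]$. Take a bump function $\chi$ equal to $1$ on $[-1,2\Lambda]$, and define
\[ \tau(x)=x+\chi(x/\rho_\gamma)\,(A(x)-x),\qquad \kappa(g)=\prod_{i=0}^{L-1}A^igA^{-i}\quad (g\in H).\]
After rescaling by $\rho_\gamma$, the map $\tau$ has $C^r$ size $O(1/L)$, so $\tau\in\G_\gamma$. The slopes of the $A^i$ lie in $[1,\Lambda]$, so the rescaled $\kappa(g)$ has $C^r$ size $O(R^re^{-Nj^\alpha})$ for all $N$. Thus $\kappa$ is a homomorphism $H\to\G_\gamma$. We have
\[ g\cdot\big(\tau\kappa(g)\tau^{-1}\big)=\kappa(g)\cdot\big(A^LgA^{-L}\big),\]
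and on each side the two factors have disjoint supports. By \eqref{eq:add}, it follows that conjugation by $A^L$ fixes $\xi$. Since $A^L(x)=\lambda x+(\lambda-1)\rho_\gamma$, Lemma \ref{lem:translate}(a) completes the proof.
\end{proof}

\subsection{Summation}
\begin{lemma}[Summation Lemma]\label{lem:sum}
Let $\xi\in H_k(\G_{>0})$ be a primitive class with $\st\xi=\xi$. Then $\xi_j=0$ in $H_k(G)$ for all large $j$.
\end{lemma}
\begin{proof}
Let $\ca{U}_n$ be the group of families $(g_j)_{j\ge n}$ of diffeomorphisms supported in $[0,1]$, with $\|g_j\|_r=O(j^{-N})$ for all $r,N$. Here we do \emph{not} identify families that differ in finitely many terms. The shift $\st$ acts on each $\ca{U}_n$, compatibly with the restriction maps $\ca{U}_n\to\ca{U}_{n+1}$. Let $\ca{U}\subset G^\infty$ be the direct limit.

By \eqref{eq:scales}, conjugation by $x\mapsto \frac12+x/\rho_0(j)$ is a homomorphism $\nu\colon\G_{>0}\to\ca{U}$. It satisfies $\st\circ\nu=\nu\circ D\circ \st$, where $D$ is conjugation by the dilations with factor $\rho_0(j)/\rho_0(j+1)$. By Lemma \ref{lem:dilate}, the class $\nu_*\xi$ is fixed by $\st$. Hence, for every large $n$, it comes from a primitive class $\eta\in H_k(\ca{U}_n)$ with $\st\eta=\eta$.

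Given $g\in\ca{U}_n$, translate $g_j$ to the interval $[j-n+1,j-n+2]$, and take the product over all $j$. The result is a diffeomorphism $v\mapsto v+\phi(v)$, where $\phi$ is a Schwartz function supported in $[1,\infty)$. In the coordinate $x=-1/v$, it becomes a diffeomorphism of $[-1,0]$ which is infinitely tangent to the identity at both ends. Extending by the identity, we obtain a homomorphism $\Sigma\colon\ca{U}_n\to G$.

The translation $v\mapsto v+1$ becomes $x\mapsto x/(1-x)$, and agrees on $[-1,0]$ with some $m\in G$. Therefore
\[ \Sigma(g)=\Sigma_0(g)\cdot\big(m\,\Sigma(\st g)\,m^{-1}\big),\]
where $\Sigma_0(g)$ is the contribution of $g_n$ alone. The two factors are supported in $[-1,-\frac12]$ and $[-\frac12,0]$, so they are homomorphisms with commuting images. By \eqref{eq:add}, $\Sigma_*\eta=(\Sigma_0)_*\eta+\Sigma_*\st\eta$, which gives $(\Sigma_0)_*\eta=0$. Any orientation preserving embedding of a compact interval into $\R$ extends to an element of $G$. Hence $(\Sigma_0)_*\eta=\xi_n$.
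\end{proof}

\section{Cycles on the circle}\label{sec:circle}
\subsection{The cocycle}
For orientation preserving diffeomorphisms $f,g$ of $\R$, consider the $1$-form
\[ \omega(f,g)=\log g'\cdot d(\log f'\circ g).\]
By the chain rule,
\begin{equation}\label{eq:omega}
\omega(g,h)-\omega(fg,h)+\omega(f,gh)=h^*\omega(f,g).
\end{equation}
Let $P$ be the group of diffeomorphisms of $\R$ commuting with $x\mapsto x+1$. Equation \eqref{eq:omega} shows that
\[ c=\int_\R\omega\quad\text{on }G,\qquad\quad c_P=\int_0^1\omega\quad\text{on }P\]
are group $2$-cocycles. These are the Bott--Thurston cocycles \cite{bot}. Van Est differentiation takes $c_P$ to the Gelfand--Fuks cocycle on periodic vector fields,
\begin{equation}\label{eq:gf}
\VE(c_P)(X,Y)=\int_0^1(Y'X''-X'Y'')\,dx.
\end{equation}
Let $\sr$ and $\sh$ denote conjugation by $x\mapsto-x$ and by $x\mapsto x/2$. Both are endomorphisms of $P$, and
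\begin{equation}\label{eq:rh}
\sr^*c_P=-c_P,\qquad \sh^*c_P=2c_P.
\end{equation}

\subsection{Projective subgroups}
Identify $\R/\Z$ with $\R P^1$ by $x\mapsto[\cos\pi x:\sin\pi x]$. The lifts of the orientation preserving projective transformations form a subgroup $N_1\subset P$, isomorphic to the universal cover of $\SL_2(\R)$. Put $N_2=\sh(N_1)$. The Lie algebra of $N_m$ is spanned by the vector fields $1,\ \cos2\pi mx,\ \sin2\pi mx$. Both groups contain the translations $T_a(x)=x+a$, and both are preserved by $\sr$, which corresponds to conjugation by $\on{diag}(1,-1)$.

In $\SL_2(\R)$ we will use the matrices
\[ x(a)=\begin{pmatrix}1&a\\0&1\end{pmatrix},\qquad y(b)=\begin{pmatrix}1&0\\b&1\end{pmatrix},\qquad h(u)=\begin{pmatrix}u&0\\0&u^{-1}\end{pmatrix}.\]
Every matrix near the identity has a unique expression $y(b)h(u)x(a)$, and
\begin{equation}\label{eq:xy}
x(a)y(b)=y(b/u)\,h(u)\,x(a/u),\qquad u=1+ab.
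\end{equation}
Thus $h(u)$ is a product of four matrices $x(\cdot),y(\cdot)$ with entries $O(|u-1|^{1/2})$. Moreover, $x(a)=[h(\sqrt{1+\epsilon}),x(a/\epsilon)]$ for $\epsilon=|a|^{1/2}\neq0$, and similarly for $y(b)$. Consequently:
\begin{itemize}
\item[($*$)] A matrix at a small distance $\epsilon$ from the identity is a product of six commutators of matrices at distance $O(\epsilon^{1/4})$ from the identity.
\end{itemize}

Let $\fa\subset\R^\infty$ be the space of sequences such that $a_j=O(e^{-sj})$ for some $s>0$. Let $\ca{N}$ be the group of sequences in $\SL_2(\R)$ whose entries differ from those of the identity matrix by elements of $\fa$. It is perfect, by ($*$).

\begin{lemma}\label{lem:sl2}
Conjugation by $\on{diag}(1,-1)$ acts trivially on $H_2(\ca{N})$.
\end{lemma}

The proof is given in the Appendix. The local isomorphisms $\SL_2(\R)\cong N_m$ identify $\ca{N}$ with subgroups $\ca{N}_1$ and $\ca{N}_2=\sh(\ca{N}_1)$ of $P^\infty$. Let $\ca{H}\subset P^\infty$ be generated by all $\sh^k(\ca{N}_1)$, $k\ge0$. This group is perfect, it is preserved by $\sh$ and $\sr$, and its elements satisfy $\|p\|_r\in\fa$ for all $r$.

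\subsection{An additive family of cycles}
\begin{proposition}\label{prop:circle}
There are homomorphisms $\zeta\colon\R\to H_2(P)$ and $Z\colon\fa\to H_2(\ca{H})$ with the following properties.
\begin{enumerate}
\item[(a)] $Z$ commutes with $\st$ and with all $\pi_J$, and $Z(a)_j=\zeta(a_j)$.
\item[(b)] $c_P(\zeta(a))=\ell a$ for all $a\in\R$, with a constant $\ell\neq0$.
\end{enumerate}
\end{proposition}
\begin{proof}
For every small $a\in\R$, choose two expressions for $T_a$ as in ($*$), one in $N_1$ and one in $N_2$. For $a=0$ we take the trivial expressions. Each expression defines a $2$-chain with boundary $T_a$, and the difference is a cycle. Denote its class by $\eta(a)\in H_2(P)$, and put $\zeta(a)=(1-\sr)\eta(a)$.

Consider the amalgamated product $\ca{M}=\ca{N}_1*_\fa\ca{N}_2$ along the common subgroup of translations. Since $\ca{N}$ is perfect, its Mayer--Vietoris sequence reads
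\[ H_2(\ca{N}_1)\oplus H_2(\ca{N}_2)\longrightarrow H_2(\ca{M})\stackrel{\partial}{\longrightarrow}\fa\longrightarrow0.\]
By Lemma \ref{lem:sl2}, the map $1-\sr$ vanishes on the kernel of $\partial$. It hence induces a homomorphism $\fa\to H_2(\ca{M})$. Let $Z$ be its composition with $H_2(\ca{M})\to H_2(\ca{H})$. By construction, $Z$ commutes with $\st$ and $\pi_J$.

If $a\in\fa$, then also $|a|^{1/4}\in\fa$. The expressions chosen for the $T_{a_j}$ therefore define a class in $H_2(\ca{M})$ with boundary $a$. This proves $Z(a)_j=\zeta(a_j)$. It follows that $\zeta$ is additive on some neighborhood of $0$. Indeed, otherwise there would be numbers $|a_j|,|b_j|\le e^{-j}$ with $\zeta(a_j+b_j)\neq\zeta(a_j)+\zeta(b_j)$ for all $j$, contradicting the additivity of $Z$. The germ of $\zeta$ at $0$ thus extends to a homomorphism on $\R$, and (a) holds.

For (b) we use the localized van Est theorem \cite[Section 3]{ms}: for any Lie group, $\VE$ is a homotopy equivalence from the complex of germs of smooth cochains at the identity to the Lie algebra complex. Since $H^2(\mathfrak{sl}_2)=0$, the restriction of $c_P$ to $N_m$ equals $\delta f_m$ near the identity, for some smooth function $f_m$. As $c_P$ vanishes on translations, $f_m(T_a)=\ell_ma$ for a constant $\ell_m$ and small $a$. To find this constant, evaluate $\VE(c_P)=d_{CE}\VE(f_m)$ on $X=\cos kx$ and $Y=\sin kx$, where $k=2\pi m$. By \eqref{eq:gf}, the left side is $-k^3$. Since $XY'-X'Y=k$, the right side is $\pm k\ell_m$, with a sign independent of $m$. Hence $\ell_1\neq\ell_2$. For small $a$ we get $c_P(\eta(a))=(\ell_1-\ell_2)a$, and \eqref{eq:rh} gives (b) with $\ell=2(\ell_1-\ell_2)$.
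\end{proof}

\begin{remark}
The cycles $\eta(a)$ are those of Thurston \cite{th1}. The point of the proposition is that the additivity of $\zeta$ already holds in the group $\ca{H}$ of small sequences.
\end{remark}

\section{Cycles on the line}\label{sec:line}
The Summation Lemma requires compact supports. We pass from the circle to the line by means of diffeomorphisms that are trivial near $-\infty$ and periodic near $+\infty$.

\subsection{A transfer map}
\begin{lemma}\label{lem:transfer}
Let $1\to K\to E\stackrel{q}{\to}Q\to1$ be an extension in which $K$ is perfect, and $E$ acts on $K$ by locally inner automorphisms. Let $T$ be an automorphism of $E$ with $q\circ T=q$, whose restriction to $K$ is locally inner. Then the inclusion $i\colon K\to E\times_QE$, $k\mapsto(k,1)$, is injective on $H_2$, and there is a unique homomorphism $\Phi\colon H_2(Q)\to H_2(K)$ such that
\begin{equation}\label{eq:transfer}
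i_*\Phi(q_*\eta)=(T,\id)_*\eta-\Delta_*\eta,\qquad \eta\in H_2(E).
\end{equation}
\end{lemma}
\begin{proof}
Since $H_1(K)=0$ and the action on $H_2(K)$ is trivial, the Hochschild--Serre spectral sequence gives an exact sequence
\[ H_3(E)\to H_3(Q)\to H_2(K)\to H_2(E)\to H_2(Q)\to0.\]
There is a similar sequence for the second projection $E\times_QE\to E$, whose kernel is $i(K)$. This projection is split by $\Delta$. Hence $i_*$ is injective, and its image contains the right side of \eqref{eq:transfer}. It remains to see that the right side vanishes when $\eta$ comes from $H_2(K)$. But on any finitely generated subgroup of $K$, the homomorphism $(T,\id)$ is conjugate to $\Delta$ by an element of $i(K)$.
\end{proof}

Let $E$ now be the group of diffeomorphisms of $\R$ that agree with the identity near $-\infty$, and with an element of $P$ near $+\infty$. Let $T$ be conjugation by $x\mapsto x+1$. The group $G$ is perfect \cite{ma2,th2}, so the lemma applies to $1\to G\to E\to P\to1$.

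\begin{lemma}\label{lem:period}
The resulting map $\Phi\colon H_2(P)\to H_2(G)$ satisfies $c\circ\Phi=-c_P$.
\end{lemma}
\begin{proof}
Define a cochain on $E\times_PE$ by
\[ \wt c\big((f_1,f_2),(g_1,g_2)\big)=\int_\R\big(\omega(f_1,g_1)-\omega(f_2,g_2)\big).\]
The integrand has compact support. By \eqref{eq:omega}, the coboundary of $\wt c$ is
\[ \int_L^{h_1(L)}\omega(f_1,g_1)-\int_L^{h_2(L)}\omega(f_2,g_2)\]
for large $L$, which is zero. Clearly $i^*\wt c=c$ and $\Delta^*\wt c=0$. Finally, if $\omega(f,g)=w(x)\,dx$, then the value of $(T,\id)^*\wt c$ on $(f,g)$ is
\[ \int_{-\infty}^L\big(w(x-1)-w(x)\big)\,dx=-\int_{L-1}^Lw(x)\,dx.\]
That is, $(T,\id)^*\wt c=-q^*c_P$. Now evaluate $\wt c$ on \eqref{eq:transfer}.
\end{proof}

\subsection{A right inverse to the period map}
Define $\sigma\colon\R\to H_2(G)$ by
\[ \sigma(a)=\Phi\big((\sh-1)\,\zeta(-a/\ell)\big).\]
By \eqref{eq:rh}, Proposition \ref{prop:circle} and Lemma \ref{lem:period}, this is a homomorphism with $c\circ\sigma=\id$. The factor $\sh-1$ has been inserted so that the construction can be repeated for small sequences. Put $\K=\G_{>1/2}$.

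\begin{proposition}\label{prop:line}
There is a homomorphism $z\colon\fa\to H_2(\K)$, with values in the primitive classes, which commutes with $\st$ and all $\pi_J$, and satisfies $z(a)_j=\sigma(a_j)$.
\end{proposition}
\begin{proof}
Since $\log\rho_\alpha=o(j)$, a sequence $g$ lies in $\G_\alpha$ whenever its supports lie in $[-C\rho_\alpha,C\rho_\alpha]$ and $\|g\|_r\in\fa$ for all $r$.

Fix a smooth function $\vartheta$ with $\vartheta(x)=0$ for $x\le0$ and $\vartheta(x)=1$ for $x\ge1$. For $p\in\ca{H}$, let $\wh p=\id+\vartheta\cdot(p-\id)\in E^\infty$. Given finitely many elements of $\G_\alpha$, we may cut off $\wh p-\id$ to the right of their supports, and obtain an element of $\G_\alpha$. The same holds for $\wh p^{\,-1}$. Hence conjugation by $\wh p$ is a locally inner automorphism of $\K$. The sequences $\wh{p_1}\,\wh{p_2}$, $T(\wh p)$, $\sh(\wh p)$ differ from $\wh{p_1p_2}$, $\wh p$, $\wh{\sh(p)}$ by elements of $\K$ with bounded supports. It follows that $\ca{E}=\{k\wh p\,|\ k\in\K,\ p\in\ca{H}\}$ is a subgroup of $E^\infty$, and that the extension
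\[ 1\to\K\to\ca{E}\to\ca{H}\to1\]
is preserved by $T,\sh,\st$ and $\pi_J$.

The quotient $\ca{E}/\K'$ is a central extension of the perfect group $\ca{H}$ by $H_1(\K)$, classified by a homomorphism $d\colon H_2(\ca{H})\to H_1(\K)$. Its commutator subgroup $\ca{Q}=\ca{E}'/\K'$ is the quotient of the universal central extension of $\ca{H}$ by $\ker d$. Hence the projection $\ca{Q}\to\ca{H}$ identifies $H_2(\ca{Q})$ with $\ker d$. By Lemma \ref{lem:dilate}, $\sh$ acts trivially on $H_1(\K)$, so that $d\circ(\sh-1)=0$. We may thus regard $\sh-1$ as a map $H_2(\ca{H})\to H_2(\ca{Q})$.

The automorphism $T$ changes elements of $\ca{E}/\K'$ by central factors, so it is the identity on $\ca{Q}$. By Lemma \ref{lem:translate}, the extension $1\to\K'\to\ca{E}'\to\ca{Q}\to1$ satisfies all hypotheses of Lemma \ref{lem:transfer}. Let $z(a)$ be the image in $H_2(\K)$ of
\[ \Phi\big((\sh-1)\,Z(-a/\ell)\big)\in H_2(\K').\]
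It is primitive because $\K'$ is perfect. Each step commutes with $\st$ and $\pi_J$. Since $\ca{E}'\times_{\ca{Q}}\ca{E}'$ consists of sequences in $E\times_PE$, we may take the $j$-th term of \eqref{eq:transfer}, which gives $z(a)_j=\sigma(a_j)$.
\end{proof}

\section{Godbillon--Vey classes of foliations}\label{sec:gv}
\subsection{The Pontryagin product}
Any two classes $x,y\in H_\bullet(G)$ come from subgroups supported in disjoint compact intervals, the first to the left of the second. Their \emph{Pontryagin product} $x*y$ is the image of $x\times y$ under the multiplication of these commuting subgroups. It does not depend on the choices. No element of $G$ interchanges the two intervals, so there is no evident reason for this product to be commutative.

\begin{theorem}\label{th:commute}
For all $a,b\in\R$, we have $\sigma(a)*\sigma(b)=\sigma(b)*\sigma(a)$ in $H_4(G)$.
\end{theorem}
\begin{proof}
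We first lift the commutator to small sequences. Let $S$ be conjugation by the translations $x\mapsto x+\rho_{1/2}(j)$. By Lemma \ref{lem:translate}, it acts trivially on $H_\bullet(\G_{>0})$. The supports of elements of $\K$ are at distance $o(\rho_{1/2})$ from the origin, so
\[ \mu\colon\K\times\K\to\G_{>0},\qquad\mu(g,h)=g\cdot S(h)\]
is a homomorphism. For primitive classes $x,y\in H_2(\K)$, put
\[ B(x,y)=\mu_*(x\times y-y\times x)\in H_4(\G_{>0}).\]
This is biadditive and alternating, and $B(x,y)_j=x_j*y_j-y_j*x_j$. We will need three more properties.

First, $B(x,y)$ is primitive. Indeed, $\mu_*(x\times1)=\mu_*(1\times x)$, and we denote this class again by $x$; similarly for $y$. For $w=\mu_*(x\times y)$, the primitivity of $x$ and $y$ then gives
\[ \Delta_*w=w\times1+1\times w+x\times y+y\times x.\]
The sum of the last two terms is symmetric in $x,y$, and so it cancels in $B(x,y)$. Second, it is clear that $\pi_JB(x,y)=B(\pi_Jx,\pi_Jy)$. Third,
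\[ \st B(x,y)=B(\st x,\st y).\]
To see this, note that $\st\circ\mu=D\circ\mu\circ(D^{-1}\st\times D^{-1}\st)$, where $D$ is conjugation by the dilations with factor $\rho_{1/2}(j+1)/\rho_{1/2}(j)$. Now apply Lemma \ref{lem:dilate}, for $\beta=\frac12$ and for $\beta=0$.

Next, we make the pair $(a,b)$ small. Since $\SL_2(\Q)$ is dense in $\SL_2(\R)$, every unit vector $v\in\R^2$ satisfies $|Av|<\frac12$ for some $A\in\SL_2(\Q)$. By compactness of the circle, finitely many matrices $A$ suffice. We can therefore choose vectors $v_j=(a_j,b_j)$ with
\begin{equation}\label{eq:euclid}
v_1=(a,b),\qquad v_{j+1}=A_jv_j,\qquad |v_{j+1}|\le\tfrac12|v_j|,
\end{equation}
where the $A_j$ lie in a finite subset of $\SL_2(\Q)$. The sequences $\mathbf{a}=(a_j)$ and $\mathbf{b}=(b_j)$ belong to $\fa$. Consider the primitive class
\[ \xi=B\big(z(\mathbf{a}),z(\mathbf{b})\big).\]
Partition $\N$ into finitely many sets $J$ on which $A_j$ is constant. For each $J$, the pair $(\pi_J\st\mathbf{a},\pi_J\st\mathbf{b})$ is obtained from $(\pi_J\mathbf{a},\pi_J\mathbf{b})$ by a single matrix in $\SL_2(\Q)$. An alternating biadditive map on a $\Q$-vector space $V$ factors through $\wedge^2_\Z V=\wedge^2_\Q V$, and so takes the same value on two such pairs. Hence $\pi_J\st\xi=\pi_J\xi$ for each $J$. By \eqref{eq:partition}, $\st\xi=\xi$.

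The Summation Lemma \ref{lem:sum} now shows that, for large $j$,
\[ \sigma(a_j)*\sigma(b_j)-\sigma(b_j)*\sigma(a_j)=\xi_j=0.\]
The left side depends only on $a_j\wedge b_j\in\wedge^2_\Q\R$, which is equal to $a\wedge b$.
\end{proof}

\begin{example}
If $a/b$ is the golden ratio $\varphi$, one may use the same matrix at every step. The substitution $(a,b)\mapsto(a-b,\,2b-a)$ has determinant one, and multiplies $(\varphi,1)$ by $\varphi^{-2}$.
\end{example}

\subsection{Whitehead products}
We will use the following results of Mather \cite{ma2}; see also \cite{th2,seg,mor}. The space $\BG$ is $2$-connected, and there is an isomorphism $H_\bullet(G)\cong H_\bullet(\Omega\BG)$ taking $*$ to the Pontryagin product of the loop space. In particular,
\[ H_2(G)\cong\pi_2(\Omega\BG)=\pi_3(\BG).\]
Under this identification, the Godbillon--Vey number is a non-zero constant multiple of $c$; this is Thurston's formula (see \cite{bot}). Rescaling the argument of $\sigma$, we obtain a homomorphism
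\[ s\colon\R\to\pi_3(\BG),\qquad\GV\circ\, s=\id.\]

\begin{theorem}\label{th:whitehead}
The Whitehead product $[s(a),s(b)]\in\pi_5(\BG)$ vanishes for all $a,b\in\R$.
\end{theorem}
\begin{proof}
Let $X=\Omega\BG$, and write $\pi_k=\pi_k(X)$. By Samelson's theorem \cite{sam}, the Hurewicz map $\pi_4\to H_4(X)$ takes a Whitehead product to the commutator in the Pontryagin ring, up to sign. By Theorem \ref{th:commute}, $[s(a),s(b)]$ lies in the kernel of this map. We claim that the kernel is annihilated by $8$. The theorem then follows from $[s(a),s(b)]=8\,[s(a/8),s(b)]$.

Let $X\to X_3$ be the Postnikov stage with homotopy groups $\pi_2,\pi_3$. There is a natural exact sequence $H_5(X_3)\to\pi_4\to H_4(X)$. The squaring map $\psi$ of the loop space acts as multiplication by $2$ on all homotopy groups. By the Serre spectral sequence, $H_5(X_3)$ has a filtration whose graded pieces are subquotients of
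\[ H_5(K(\pi_2,2)),\qquad\pi_2\otimes\pi_3,\qquad H_5(K(\pi_3,3))=\pi_3/2\pi_3.\]
On each of these groups, $\psi$ acts as multiplication by $4$. For the first one, it is enough to check this for finitely generated $\pi_2$. It then follows from the K\"unneth formula, since $H_5(K(C,2))$ is $\Z/2$ for a cyclic group $C$ of even order, and zero for all other cyclic groups \cite{em}. Hence $(\psi-4)^3=0$ on $H_5(X_3)$. On the image in $\pi_4$, this operator is $(2-4)^3=-8$.
\end{proof}

\subsection{Realization}
Let $a_1,\ldots,a_n\in\R$. The $8$-skeleton $W$ of $(S^3)^n$, for the product cell structure, is obtained from a wedge of $n$ spheres by attaching $6$-cells along their pairwise Whitehead products. By Theorem \ref{th:whitehead}, there is a map
\begin{equation}\label{eq:W}
W\to\BG
\end{equation}
which represents $s(a_i)$ on the $i$-th sphere. For $n=2$ we have $W=S^3\times S^3$, and $\GV_2$ takes its fundamental class to $a_1\wedge a_2$. This proves:

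\begin{corollary}
The discontinuous invariant $\GV_2\colon H_6(\BG;\Z)\to\wedge^2_\Q\R$ is surjective.
\end{corollary}

\begin{proof}[Proof of Theorem \ref{th:main}]
Write $u=\sum_{i=1}^na_iu_i$, where $a_1,\ldots,a_n$ is a basis for the $\Q$-span of the periods, and $u_i\in H^3(M;\Q)$. By a theorem of Serre \cite{se}, every rational class of odd degree on a finite complex has a non-zero multiple that is pulled back from the generator on a sphere. After rescaling the $a_i$, we may thus assume that the $u_i$ are the pullbacks of the generators under a map $M\to(S^3)^n$. If $\dim M\le8$ or $n\le2$, this map can be deformed into $W$. Composing with \eqref{eq:W}, we obtain a Haefliger structure on $M$, with trivial normal bundle and with Godbillon--Vey class $u$.

A cooriented hyperplane field provides an embedding of this normal bundle into $TM$, as a complement to the hyperplanes. Given such data on a closed manifold, Thurston's existence theorem \cite{th3} gives a $C^\infty$ foliation whose Haefliger structure and tangent hyperplane field are homotopic to the given ones. Its Godbillon--Vey class is $u$.
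\end{proof}

\begin{remark}
There is no conflict with \eqref{eq:gff}. The matrices in \eqref{eq:euclid} depend discontinuously on $(a,b)$, and the foliations obtained here do not form a smooth family. Thus an invariant of smooth foliations can be rigid under deformations and still take a continuum of values on a fixed closed manifold. The infinite product in the Summation Lemma is the step which has no counterpart for piecewise linear foliations, in agreement with Tsuboi's rationality theorem \cite{ts1}.
\end{remark}

\begin{appendix}
\section{Proof of Lemma \ref{lem:sl2}}
The diagonal subgroup $\ca{A}=h(1+\fa)$ of $\ca{N}$ is fixed pointwise under conjugation by $\on{diag}(1,-1)$. It therefore suffices to show that the cokernel $C$ of $H_2(\ca{A})\to H_2(\ca{N})$ is zero. The argument is in the spirit of the calculations with symbols by Dennis and Stein \cite{ds}, but it uses only matrices near the identity.

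Let $\wt{\ca{N}}$ be the quotient of the universal central extension of $\ca{N}$ by the image of $H_2(\ca{A})$. It is a perfect central extension of $\ca{N}$ by $C$, in which the preimage $\wt{\ca{A}}$ of $\ca{A}$ is abelian. We will construct a splitting of this extension, which forces $C=0$. Write $\epsilon_s=(e^{-sj})\in\fa$ for $s>0$. Any given element of $\fa$ lies in $\epsilon_s\fa$ for all small $s$.

\begin{lemma}
The homomorphisms $x,y\colon\fa\to\ca{N}$ have $\ca{A}$-equivariant lifts to homomorphisms $\wt x,\wt y\colon\fa\to\wt{\ca{N}}$.
\end{lemma}
\begin{proof}
We treat the case of $x$. Let $U$ be the preimage of $x(\fa)$, and let $\lambda\in1+\fa$ act on $U$ through conjugation by $h(\sqrt\lambda)$. The commutator in $U$ defines a biadditive map $\varpi\colon\fa\times\fa\to C$, with $\varpi(\lambda a,\lambda a')=\varpi(a,a')$. Adding these identities for $\lambda=1\pm\epsilon_s$ gives $\varpi(2\epsilon_sa,\epsilon_sa')=0$. Hence $\varpi=0$, and $U$ is abelian.

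Let $\theta_s$ be the endomorphism of $U$ given by the action of $1+\epsilon_s$, minus the identity. It vanishes on $C$, so it may be regarded as a map $\fa\to U$, lifting $a\mapsto x(\epsilon_sa)$. Put $\wt x(a)=\theta_s(a/\epsilon_s)$ for small $s$. This does not depend on $s$, because it equals $\theta_s\theta_{s'}(a/\epsilon_s\epsilon_{s'})$ for small $s,s'$, and the operators $\theta_s,\theta_{s'}$ commute. The map $\wt x$ is additive, and it is equivariant since $\ca{A}$ is abelian.
\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:sl2}]
By \eqref{eq:xy}, we may define $\langle a,b\rangle\in\wt{\ca{A}}$, lifting $h(1+ab)$, by
\[ \wt x(a)\,\wt y(b)=\wt y(b/u)\,\langle a,b\rangle\,\wt x(a/u),\qquad u=1+ab.\]
Applying this rule twice, to $\wt x(a)\wt x(a')\wt y(b)$ and to $\wt x(a)\wt y(b)\wt y(b')$, gives
\begin{align}
\langle a+a',b\rangle&=\big\langle a,\tfrac{b}{1+a'b}\big\rangle\,\langle a',b\rangle,\label{eq:s1}\\
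\langle a,b+b'\rangle&=\langle a,b\rangle\,\big\langle\tfrac{a}{1+ab},b'\big\rangle.\label{eq:s2}
\end{align}
Conjugation by the abelian group $\wt{\ca{A}}$ gives
\begin{equation}\label{eq:s3}
\langle\lambda a,b\rangle=\langle a,\lambda b\rangle,\qquad\lambda\in1+\fa.
\end{equation}
Call a sequence in $\fa$ \emph{regular} if its terms are non-zero. For regular $b$, define $\chi_b$ on the group $1+b\fa$ by $\chi_b(1+ab)=\langle a,b\rangle$. Equations \eqref{eq:s1} and \eqref{eq:s3} say that $\chi_b$ is a homomorphism. In the same way, \eqref{eq:s2} and \eqref{eq:s3} show that for regular $a$, the formula $\chi^a(1+ab)=\langle a,b\rangle$ defines a homomorphism on $1+a\fa$.

Suppose that $a$ and $b$ are both regular. By \eqref{eq:s3}, $\chi_b$ and $\chi^a$ agree on $1+\lambda ab$ for all $\lambda\in1+\fa$. The quotients $(1+\lambda ab)/(1+ab)$ exhaust $1+ab\,\fa$, so $\chi_b=\chi^a$ on this subgroup. Now let $b,b'$ be regular, and let $u-1\in b\fa\cap b'\fa$. For $a=\epsilon_s$ with $s$ small we have $u-1\in ab\,\fa\cap ab'\fa$, and therefore
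\[ \chi_b(u)=\chi^a(u)=\chi_{b'}(u).\]
Any two elements of $1+\fa$ lie in a common subgroup $1+\epsilon_s\fa$. Hence the $\chi_b$ combine to a homomorphism $\wt h\colon1+\fa\to\wt{\ca{A}}$ lifting $h$. The identity $\langle a,b\rangle=\wt h(1+ab)$ holds for regular $b$ by construction. It extends to all $b$ by \eqref{eq:s2}, since every element of $\fa$ is a sum of two regular ones.

It follows that the set of products $\wt y(b)\,\wt h(u)\,\wt x(a)$ is closed under multiplication. It maps bijectively onto $\ca{N}$, and so defines the required splitting.
\end{proof}
\end{appendix}

\end{document}
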